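\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}
\title{Variation inequalities for Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorems of Makarov, Bourgain and Jones--M\"uller give points at which a dyadic martingale, or a harmonic function on the disc, controls its own total variation. We prove that the same is true, on a set of full dimension, for the Poisson semigroup subordinated to an arbitrary Feller semigroup with an invariant probability measure. No symmetry, kernel estimate or Harnack inequality is assumed, and on a compact space the inequality holds at some point with absolute constants. As applications, the dyadic ergodic averages of a Markov operator on a compact space converge absolutely at some point, and the points of finite variation of a positive harmonic function on a Lipschitz domain in $\R^d$ have Hausdorff dimension $d-1$.
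\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

Let $(M_n)$ be a dyadic martingale with $M_0=0$ and differences $\Delta M_n$. Passing at each step to a half on which the martingale does not decrease, one arrives at a point where $M_n=\sum_{k\le n}|\Delta M_k|$. N.G.~Makarov \cite{Makarov} obtained many comparable points by a change of measure. If the differences are uniformly bounded and the variation diverges, then
\begin{equation}\label{eq:makarov}
\liminf_{n\to\infty}\frac{M_n}{\sum_{k\le n}|\Delta M_k|}>0
\end{equation}
on a set of Hausdorff dimension one.

For harmonic functions even one such point is hard to find. W.~Rudin \cite{Rudin} constructed bounded analytic functions with infinite variation on almost every radius. J.~Bourgain \cite{Bourgain1} proved that the radii of finite variation nevertheless form a set of dimension one, and in \cite{Bourgain2} he treated convolutions of positive measures. P.W.~Jones and P.F.X.~M\"uller \cite{JM} found the counterpart of \eqref{eq:makarov} for Bloch functions and used it to settle Anderson's conjecture.

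These theorems have since been carried over to one setting after another. V.P.~Havin and P.A.~Mozolyako \cite{HM} treated positive harmonic functions on $C^2$ domains in $\R^d$, and P.F.X.~M\"uller and K.~Riegler \cite{MR} treated Bloch functions on the ball. On Lipschitz domains, the points of finite variation have dimension at least $(d-1)/2$ by \cite{FMR}, and at least $d-2+\gamma$ by J.~Fromherz \cite{Fromherz}, where $\gamma>0$ depends on the domain. M.~Passenbrunner \cite{Pass}, whose article is our starting point, proved \eqref{eq:makarov} for sparse piecewise polynomial analogues of martingales. Each of these proofs uses the geometry of the underlying space. By contrast, the almost everywhere theory, which concerns the $q$-variation for $q>2$, is available for abstract semigroups; see C.~Le~Merdy and Q.~Xu \cite{LX}.

We show that the total variation has an abstract theory as well. Let $(T_t)$ be a Feller semigroup on a space $E$ with $T_t1=1$. Its Poisson semigroup is
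\[
P_y=\int_0^\infty\eta(s)\,T_{y^2s}\dif s,\qquad \eta(s)=(4\pi)^{-1/2}s^{-3/2}e^{-1/(4s)}.
\]
We call $u:E\times(0,\infty)\to\R$ \emph{harmonic} if each $u(\cdot,y)$ is bounded and continuous and $u(\cdot,y+s)=P_su(\cdot,y)$. Its variation is
\[
V(x,y)=\int_y^1|\partial_su(x,s)|\dif s .
\]
Our main result is Theorem~\ref{thm:main}. For compact $E$ it says that if $|y\partial_yu|\le1$, then there is a point $x$ with
\begin{equation}\label{eq:main}
u(x,y)-u(x,1)\ge c\,V(x,y)-C,\qquad 0<y\le1,
\end{equation}
where $c,C>0$ are \emph{absolute} constants. If $c,C$ may depend on the point, then \eqref{eq:main} holds on a set of full dimension (Definition~\ref{def:full}). On a closed manifold this implies full Hausdorff dimension.

Theorem~\ref{thm:positive} is the corresponding form of Bourgain's theorem. If $u\ge0$, then $V(\cdot,0)<\infty$ on a set of full dimension. Moreover, if $\mu$ is an invariant probability measure and $\int u(\cdot,1)\dif\mu=1$, then
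\begin{equation}\label{eq:small}
\mu\{V(\cdot,y)\le M\}\ge c\,y^{C/M^2},\qquad M\ge C,\quad 0<y\le1,
\end{equation}
again with absolute constants. Some averaging in time, such as the passage from $T_t$ to $P_y$, is necessary: for the rotation group, $t\mapsto T_tf(x)$ can have infinite variation at every $x$. Our results cover a large class of such averages. Section~\ref{sec:appl} applies them to ergodic averages, to Lipschitz domains, where they give the optimal dimension $d-1$, and to Fourier series.

The idea of biasing a measure by the signs of the differences and then telescoping comes from \cite{Makarov,Bourgain1,HM}; see also \cite{Pass,Fromherz}. Here we change the measure on the \emph{time axis} of the Markov process, where the required Harnack inequalities can be proved directly (Section~\ref{sec:measure}). Section~\ref{sec:mart} contains the martingale identities and a reproducing formula of Calder\'on type. In Section~\ref{sec:var} we find a point that is good for all scales at once by maximizing a potential, an idea familiar from the rising sun lemma.

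We now fix the setting. Throughout, $E$ is a metric space and $(X_t,\mathscr F_t,\mathbb P_x)$ is a Markov process on $E$ with right-continuous paths, infinite lifetime and semigroup $T_tf(x)=\E_xf(X_t)$. Functions are real and Borel. We say that $(T_t)$ is \emph{Feller} if $E$ is locally compact and separable and $(T_t)$ acts strongly continuously on $C_0(E)$. For a finite measure or integrable function $\psi$ on $[0,\infty)$ put
\[
T[\psi]f=\int T_sf\,\psi(\mathrm ds),\qquad A_tf=\frac1t\int_0^tT_sf\dif s .
\]
Then $T[\psi*\psi']=T[\psi]T[\psi']$. We write $\psi^t(s)=t^{-1}\psi(s/t)$ and $\ell_m=2^{-m}$. A function $\psi$, extended by zero to $\R$, is \emph{admissible} if for some $\alpha\in(0,1]$
\[
\int\psi=0,\qquad\int|\psi(s)|(1+|s|)^\alpha\dif s<\infty,\qquad\sup_{h\ne0}|h|^{-\alpha}\|\psi(\cdot-h)-\psi\|_1<\infty .
\]
For example, $y\partial_yP_y=T[\chi^{y^2}]$, where $\chi=-2(s\eta)'$ is admissible with $\alpha=1/4$. In particular, if $u$ is harmonic then $y\mapsto u(\cdot,y)$ is $C^1$ in the supremum norm. For the rotation $X_t=X_0+t$ of the circle, $T_s$ is defined for all real $s$. In that case kernels may be supported on the whole line, except in Lemma~\ref{lem:bloch} and Section~\ref{sec:bounded}.

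Constants $c,C$ and those implied by $\lesssim$ depend only on the kernels and on the constants named in the hypotheses. They do not otherwise depend on the process.

\begin{defin}\label{def:full}
Let $\mu$ be an invariant probability measure. A set $F\subset E$ has \emph{full dimension} if for every $\varepsilon>0$ and every lower semicontinuous $\Psi:E\to[0,\infty]$ with $\int\Psi\dif\mu<\infty$, there is $x\in F$ such that $A_t\Psi(x)=O(t^{-\varepsilon})$ as $t\to0$.
\end{defin}

\begin{lem}\label{lem:dim}
Suppose that there are a measure $\pi$ and numbers $D,L,b>0$ such that
\[
\pi(B(x,r))\lesssim r^D,\qquad\mu(U)\lesssim\pi(U)^{1/2},\qquad A_{r^b}\one_{B(x,Lr)}(x)\gtrsim1
\]
for all $x$, all small $r$ and all open $U$. Then every set of full dimension has Hausdorff dimension at least $D$.
\end{lem}
\begin{proof}
Let $\dim F<D-4\varepsilon$. For large $k$ there are open sets $U_k$, each a union of $O(2^{k(D-4\varepsilon)})$ balls of radius $(L+1)\ell_k$, such that each $x\in F$ satisfies $B(x,L\ell_k)\subset U_k$ infinitely often. Since $\mu(U_k)=O(2^{-2\varepsilon k})$, the function $\Psi=\sum_k2^{\varepsilon k}\one_{U_k}$ is integrable. For $x\in F$ we have $A_t\Psi(x)\gtrsim t^{-\varepsilon/b}$ along a sequence $t\to0$. So $F$ does not have full dimension.
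\end{proof}

The lemma applies, with $b=2$, to the heat semigroup of a closed manifold.

\section{Change of measure}\label{sec:measure}

Fix $0<\lambda\le10^{-3}$. Let $\sigma_m:\R\to[-1,1]$, $m\ge0$, be measurable functions that vanish on a common half-line $(-\infty,t_0]$. Put $\sigma_{-1}=0$ and $\rho_{-1}=J_{-1}=1$, and solve successively
\begin{equation}\label{eq:ode}
\ell_m\rho_m'=J_{m-1}-J_m,\qquad J_m=(1+\lambda\sigma_m)\rho_m,\qquad\rho_m=1\text{ on }(-\infty,t_0].
\end{equation}
The solutions are positive, and $\rho_m(t)$ depends only on the controls $\sigma_j$ before time $t$. We call such a system a \emph{cascade}. One may think of mass entering level $0$ at unit rate and moving from level $m$ to level $m+1$ at rate $(1+\lambda\sigma_m)/\ell_m$. The outflow $J_n(t)\dif t$ is our new measure.

\begin{lem}\label{lem:harnack}
For every cascade, all $m\ge0$ and all $s,t\in\R$,
\begin{gather}
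2^{-20\lambda}\le\rho_{m-1}/\rho_m\le2^{20\lambda},\qquad\ell_m|\rho_m'|\le13\lambda\rho_m\quad\text{a.e.},\label{eq:harnack}\\
\rho_m(t+s)\lesssim(1+|s|/\ell_m)^{40\lambda}\rho_m(t).\label{eq:shift}
\end{gather}
In particular, $\sum_{m\ge0}\ell_m\rho_m\le3$ and $\sum_{m\ge0}\ell_m\rho_m^2\le3$.
\end{lem}
\begin{proof}
Put $p_m=\rho_{m-1}/\rho_m$ and $r_m=\ell_m\rho_m'/\rho_m$, with $r_{-1}=0$. Then
\[
r_m=(1+\lambda\sigma_{m-1})p_m-(1+\lambda\sigma_m),\qquad\ell_m(\log p_m)'=\tfrac12r_{m-1}-r_m .
\]
Assume inductively that $|r_{m-1}|\le13\lambda$. Where $p_m\ge1+10\lambda$ we have $r_m\ge7\lambda$, so $p_m$ decreases. Where $p_m\le1-10\lambda$ we have $r_m\le-7\lambda$, so $p_m$ increases. As $p_m(t_0)=1$, it follows that $|p_m-1|\le10\lambda$ everywhere, and hence $|r_m|\le13\lambda$. This gives \eqref{eq:harnack}.

For \eqref{eq:shift}, let $k\in\{0,\dots,m\}$ be maximal with $\ell_k\ge|s|$, and let $k=-1$ if $|s|>1$. Then $\rho_k(t+s)\le2\rho_k(t)$. Passing from level $m$ to level $k$ and back costs a factor $2^{40\lambda(m-k)}$.
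\end{proof}

Let $\theta_m(s)=\ell_m^{-1}e^{-s/\ell_m}\one_{s\ge0}$ for $m\in\mathbb Z$.

\begin{lem}\label{lem:flux}
For every cascade, $0\le m\le n$ and $t\in\R$,
\begin{equation}\label{eq:flux}
\int_t^{t+\ell_m}J_n\le3\ell_m\rho_m(t),\qquad\int_t^{t+4\ell_m}J_n\ge\ell_m\rho_m(t).
\end{equation}
For all $m,n\ge0$ and $s,t\in\R$,
\begin{equation}\label{eq:conv}
(J_n*\theta_{m-1})(t-s)\lesssim2^{20\lambda(m-n)_+}(1+|s|/\ell_m)^{40\lambda}\rho_m(t).
\end{equation}
For $m<0$ we have $J_n*\theta_{m-1}\lesssim1$.
\end{lem}
\begin{proof}
By \eqref{eq:ode}, $J_n=J_m-R'$, where $R=\sum_{m<j\le n}\ell_j\rho_j$. By \eqref{eq:harnack} we have $0\le R\le1.1\,\ell_m\rho_m$, and on $[t,t+4\ell_m]$ both $\rho_m$ and $J_m$ lie between $0.9\rho_m(t)$ and $1.1\rho_m(t)$. Integration gives \eqref{eq:flux}.

If $m\le n$, split the convolution into intervals of length $\ell_m$ and use \eqref{eq:flux} and \eqref{eq:shift}. If $m>n$, use $J_n\lesssim2^{20\lambda(m-n)}\rho_m$ and \eqref{eq:shift}. The last assertion follows from \eqref{eq:flux} at level $0$.
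\end{proof}

\begin{lem}\label{lem:L2}
If $I$ is an interval with $|I|\ge1$, then $\int_IJ_n^2\lesssim e^{2\lambda^2n}|I|$.
\end{lem}
\begin{proof}
Completing the square gives $2J_m(\rho_{m+1}-\rho_m)\le\rho_{m+1}^2-\rho_m^2+\lambda^2\rho_m^2$. Therefore
\begin{align*}
\Big(\sum_{m=0}^n\ell_m\rho_m^2\Big)'&=2\rho_0+2\sum_{m=0}^{n-1}J_m(\rho_{m+1}-\rho_m)-2J_n\rho_n\\
&\le1-(1-2\lambda)\rho_n^2+\lambda^2\sum_{m=0}^{n-1}\rho_m^2 .
\end{align*}
So $z_n=\int_I\rho_n^2$ satisfies $z_n\le2(|I|+3)+2\lambda^2\sum_{m<n}z_m$. By induction, $z_n\le2(|I|+3)(1+2\lambda^2)^n$.
\end{proof}

\section{Martingales from semigroups}\label{sec:mart}

Let $K_m=T[\theta_m]$. Let $\phi=\theta_0*\theta_1*\cdots$, which is the density of a convergent sum of independent exponential variables. To a bounded function $f$ we associate
\[
f_m=T[\phi^{\ell_m}]f,\qquad\Delta_m=f_{m+1}-f_m,\qquad a_m=K_{m-1}|\Delta_m|,\qquad m\in\mathbb Z .
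\]
The Laplace transform of $\phi$ satisfies $(1+z)\hat\phi(z)=\hat\phi(z/2)$. So the kernel of $\Delta_m$ has transform $\ell_mz\,\hat\phi(\ell_mz)$, and
\begin{equation}\label{eq:relations}
f_m=K_mf_{m+1},\qquad\Delta_m=2K_m\Delta_{m+1},\qquad|\Delta_m|\le2a_{m+1}.
\end{equation}

\subsection{Drifts}
For bounded progressively measurable processes $Y,Z$ we say that $Y$ has \emph{drift} $Z$ if $Y_t-\int_0^tZ_s\dif s$ is a martingale. In such statements, functions on $E$ are evaluated at $X_t$.

\begin{lem}\label{lem:drift}
Let $g$ be a bounded function.
\begin{enumerate}[(i)]
\item $K_mg$ has drift $\ell_m^{-1}(K_mg-g)$.
\item If $Y$ has drift $Z$ and $w$ is bounded, adapted and uniformly Lipschitz, then $wY$ has drift $w'Y+wZ$.
\item Let $J$ be bounded, progressively measurable for $t\ge0$ and deterministic for $t<0$. If $\int_0^\infty(1+s)|q(s)|\dif s<\infty$ and
\[
D(t,x)=\int_0^\infty\!\!\int_0^\infty J(t-r)\,q(r+s)\,T_sg(x)\dif s\dif r,
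\]
then $D(t,X_t)$ has drift $J\cdot T[q]g-(J*q)\,g$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), differentiate $T_tK_mg=\ell_m^{-1}\int_t^\infty e^{(t-s)/\ell_m}T_sg\dif s$ and use the Markov property. For (ii), write
\[
w_tY_t-w_sY_s=w_s(Y_t-Y_s)+\int_s^tw_r'Y_t\dif r .
\]
Conditionally on $\mathscr F_s$, we may replace $Y_t-Y_s$ by $\int_s^tZ$ and the last $Y_t$ by $Y_r+\int_r^tZ$. Fubini's theorem gives the claim.

In (iii) we have $D(t,X_t)=\E(G_t\mid\mathscr F_t)$, where
\[
G_t=\int_{-\infty}^t\int_t^\infty J(r)q(s-r)g(X_s)\dif s\dif r .
\]
This function is Lipschitz, with $G_t'=J(t)\int_0^\infty q(s)g(X_{t+s})\dif s-(J*q)(t)g(X_t)$. Hence the drift is $\E(G_t'\mid\mathscr F_t)$, which is the stated expression.
\end{proof}

Consider a cascade whose controls are deterministic for $t\le0$ and progressively measurable for $t>0$. By (i), $f_m$ has drift $-\Delta_m/\ell_m$. By (ii), \eqref{eq:ode} and summation by parts, for $0\le n\le N+1$ the process $\sum_{m=0}^N\ell_m\rho_mf_{m\wedge n}$ has drift
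\begin{equation}\label{eq:drift}
f_0-J_Nf_n+\lambda\sum_{m=0}^{n-1}\sigma_m\rho_m\Delta_m-\frac{\Delta_n}{\ell_n}\sum_{m=n}^N\ell_m\rho_m .
\end{equation}

\subsection{Dominated sequences}
We next bound other variations in terms of the differences $\Delta_m$.

\begin{defin}\label{def:dom}
A sequence $(v_k)_{k\ge0}$ of non-negative functions is \emph{dominated by $f$}, with constants $\Lambda>0$ and $\delta\in(0,1]$, if there are positive measures $\kappa_{km}$ such that
\[
v_k\le\sum_{m\in\mathbb Z}T[\kappa_{km}]a_m,\qquad\int(1+|s|/\ell_m)^\delta\,\kappa_{km}(\mathrm ds)\le\Lambda2^{-\delta|k-m|}.
\]
We write $V_n=\sum_{k=0}^{n-1}v_k$.
\end{defin}

By \eqref{eq:relations}, it suffices to verify this with $|\Delta_m|$ or $|\Delta_{m+1}|$ in place of $a_m$. The same relations give, for $M\le k\le N$, the reproducing formula
\begin{equation}\label{eq:calderon}
2f_{N+1}-f_N=f_M+2\sum_{m=M}^{k-1}K_m\Delta_{m+1}+2\Delta_k+2\sum_{m=k}^{N-1}(I-K_m)\Delta_{m+1}.
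\end{equation}

\begin{lem}\label{lem:dom}
If $\psi$ is admissible, then both sequences
\[
v_k=|T[\psi^{\ell_k}]f|\qquad\text{and}\qquad v_k=\int_{\ell_{k+1}}^{\ell_k}|T[\psi^t]f|\,\frac{\mathrm dt}t
\]
are dominated by $f$, with constants depending only on $\psi$.
\end{lem}
\begin{proof}
Let $t\in[\ell_{k+1},\ell_k]$ and apply $T[\psi^t]$ to \eqref{eq:calderon}. In $L^1$ we have $\psi^t*\phi^{\ell_N}\to\psi^t$ as $N\to\infty$, and $\psi^t*\phi^{\ell_M}\to0$ as $M\to-\infty$. Hence
\[
|T[\psi^t]f|\le2T[|\psi^t|]|\Delta_k|+2\sum_{m\in\mathbb Z}T[|q_m|]|\Delta_{m+1}|,
\]
where $q_m=\psi^t*\theta_m$ for $m<k$ and $q_m=\psi^t-\psi^t*\theta_m$ for $m\ge k$. In these two cases $\|q_m\|_1$ is at most
\[
\int|\psi^t(s)|\,\|\theta_m(\cdot-s)-\theta_m\|_1\dif s\qquad\text{and}\qquad\int\theta_m(s)\|\psi^t(\cdot-s)-\psi^t\|_1\dif s,
\]
respectively. So $\|q_m\|_1\lesssim2^{-\alpha|k-m|}$. Also $\int|q_m|(1+|s|/\ell_{m\wedge k})^\alpha\lesssim1$. By Cauchy--Schwarz,
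\[
\int|q_m|(1+|s|/\ell_m)^{\alpha/4}\le2^{\alpha|k-m|/4}\int|q_m|(1+|s|/\ell_{m\wedge k})^{\alpha/2}\lesssim2^{-\alpha|k-m|/4}.
\]
Now take $t=\ell_k$ or integrate in $t$.
\end{proof}

\begin{lem}\label{lem:bloch}
If $|y\partial_yP_yf|\le1$ for all $y>0$, then $|\Delta_m|\lesssim1$ for all $m$, and $|P_yf-f_n|\lesssim1$ whenever $\ell_n\le y^2\le\ell_{n-1}$.
\end{lem}
\begin{proof}
Let $\psi$ be admissible with $\alpha=1/4$. As in the previous proof, $\|\psi^t*\chi^r\|_1\lesssim\min(t/r,r/t)^{1/4}$. Since $\hat\chi(z)=-\sqrt z\,e^{-\sqrt z}$, comparing Laplace transforms gives
\[
\psi^t=2\int_0^\infty\psi^t*\chi^r*\chi^r\,\frac{\mathrm dr}r .
\]
By hypothesis $|T[\chi^r]f|\le1$, so $|T[\psi^t]f|\lesssim1$. Apply this to $\phi^{1/2}-\phi$ and to $\eta^r-\phi$, $1\le r\le2$.
\end{proof}

The next lemma handles gradients. It is used only for Lipschitz domains.

\begin{lem}\label{lem:grad}
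Let $Q_t$, $t>0$, be finite $\R^d$-valued kernels with $Q_{t+s}=Q_tT_s$. Suppose that for bounded $g$ the derivative $\dot T_tg=\partial_tT_tg$ exists in the supremum norm, and that
\[
|\dot T_tg|+|Q_tg|\le Lt^{-1}A_{Lt}|g|,\qquad t>0 .
\]
Then $v_k=\int_{\ell_{k+1}}^{\ell_k}T_t|Q_tf|\dif t$ is dominated by $f$, with constants depending only on $L$.
\end{lem}
\begin{proof}
Let $t\in[\ell_{k+1},\ell_k]$. Using $T_{t/2}(I-K_m)=-\ell_m\dot T_{t/2}K_m$ in the second line, we get
\begin{align*}
t\,T_t|Q_tK_mg|&\le L\int\theta_m(s)\frac t{t+s}\,T_tA_{L(t+s)}|g|\dif s,&&m<k,\\
t\,T_t|Q_t(I-K_m)g|&\le4L^2(\ell_m/t)\,T_tA_{Lt/2}^2K_m|g|,&&m\ge k .
\end{align*}
Both right-hand sides have the form $T[\kappa]|g|$ with $\int(1+s/\ell_m)^{1/2}\dif\kappa\lesssim2^{-|k-m|/2}$. Apply $Q_t$ to \eqref{eq:calderon}. The term $\Delta_k$ is covered by the hypothesis. The first line shows that $T_t|Q_tf_M|\to0$ as $M\to-\infty$. Finally, $Q_tf_N\to Q_tf$ uniformly, because $|T_{t/2+s}f-T_{t/2}f|\lesssim(s/t)\|f\|_\infty$.
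\end{proof}

\section{Variation inequalities for Markov semigroups}\label{sec:var}

In this section $0<\lambda\le\delta/1000$, with $\delta$ as in Definition~\ref{def:dom}. The constants $c,C$ do not depend on $\lambda$.

\subsection{The case of bounded differences}\label{sec:bounded}
We first treat finitely many scales. The function $\Psi$ below serves to localize the point and to obtain full dimension. For mere existence one can take $\Psi=0$.

\begin{prop}\label{prop:point}
Let $f$ be bounded with $|\Delta_m|\le1$ for all $m$, and let $(v_k)$ be dominated by $f$. Let $\Psi\ge0$ be bounded and $\beta=\inf K_0\Psi$. For every $N\ge3$ there is $x\in E$ such that $K_0\Psi(x)\le\beta+C$ and, for all $0\le n\le N-3$,
\begin{equation}\label{eq:point}
c\lambda V_n(x)+c\,2^{-20\lambda n}A_{\ell_{n+3}}\Psi(x)\le f_n(x)-f_0(x)+C(1+\beta).
\end{equation}
\end{prop}
\begin{proof}
\textsc{Step 1: Regrouping the variation.}
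Put $\kappa_m=\sum_k\kappa_{km}$. For $0\le j<m$ let $\gamma_{jm}$ be the restriction of $\kappa_m$ to $(\ell_{j+1},\ell_j]$, and let $\gamma_{mm}$ be its restriction to $[0,\ell_m]$. Then $\|\gamma_{jm}\|\lesssim2^{-\delta(m-j)}$. Define
\[
W_n=\sum_{j=0}^{n-1}\sum_{m=j}^NT[\gamma_{jm}]a_m .
\]
Since $a_m\le1$, the terms with $m<0$ or $m\ge n$ contribute at most $C$ to the bound for $V_n$ in Definition~\ref{def:dom}. So does the range $s>1$, because $\kappa_m((1,\infty))\lesssim2^{-\delta m}$. Thus
\begin{equation}\label{eq:VW}
V_n\le W_n+C,\qquad n\le N .
\end{equation}

\textsc{Step 2: The potential.}
Given a cascade, write $J=J_N$ and $q_{jm}=\gamma_{jm}*\theta_{m-1}$, and put
\[
D_j(t,x)=\sum_{m=j}^N\int_0^\infty\!\!\int_0^\infty J(t-r)\,q_{jm}(r+s)\,T_s|\Delta_m|(x)\dif s\dif r .
\]
We have $\int_r^\infty q_{jm}\lesssim\|\gamma_{jm}\|e^{-r/\ell_{j-1}}$. Therefore \eqref{eq:conv} gives
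\begin{equation}\label{eq:debt}
0\le D_j\lesssim\ell_j\,J*\theta_{j-1}\lesssim\ell_j\rho_j,\qquad J*q_{jm}\lesssim2^{-\delta(m-j)/2}\rho_m .
\end{equation}
Fix $c_1\in(0,1]$, depending only on $\Lambda$ and $\delta$, such that $c_1\sum_{j\le m}J*q_{jm}\le\rho_m$. Let $g_m=f_m-f_0+B$, with a constant $B$ to be chosen, and define for $0\le n\le N$
\[
\Phi_n(t,x)=\sum_{m=0}^N\ell_m\rho_m(t)\,g_{m\wedge n}(x)+c_1\lambda\sum_{j=0}^{n-1}D_j(t,x)-K_0\Psi(x).
\]
From $|g_m-g_n|\le|m-n|$, \eqref{eq:harnack} and \eqref{eq:debt} we obtain
\begin{equation}\label{eq:trunc}
|\Phi_N-\Phi_n|\lesssim\ell_n\rho_n,
\end{equation}
with a constant independent of $B$.

Let $S<\infty$ be the supremum of $\Phi_N(0,x)$ over all cascades and all $x\in E$. A time translate of a cascade is a cascade, so $\Phi_N\le S$ at all times for every cascade. Choose a cascade and a point $x$ with
\begin{equation}\label{eq:max}
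\Phi_N(0,x)\ge S-4^{-N}.
\end{equation}
For this cascade, $\Phi_0(0,\cdot)+K_0\Psi$ is constant. So \eqref{eq:trunc} and \eqref{eq:max} imply $K_0\Psi(x)\le\beta+C_1$, with $C_1$ independent of $B$. We may therefore take $B=3+64e^4(\beta+C_1)$ from the outset.

\textsc{Step 3: The drift of the potential.}
Start the process at $x$. Keep the chosen controls for $t\le0$, and put $\sigma_m(t)=\sgn\Delta_m(X_t)$ for $t>0$. This gives a cascade for each sample path and does not change $\Phi_n(0,x)$. Fix $n\le N-3$, and let $Z$ be the drift of $Y_t=\Phi_n(t,X_t)$.

Apply \eqref{eq:drift} with $n$ and with $0$, and use $(\sum_{m=0}^N\ell_m\rho_m)'=1-J$. We find that the first sum in $\Phi_n$ has drift at least
\[
B-3-Jg_n+\lambda\sum_{m=0}^{n-1}\rho_m|\Delta_m|-C\rho_n .
\]
By Lemma~\ref{lem:drift}(iii), $\sum_{j<n}D_j$ has drift
\[
JW_n-\sum_{j=0}^{n-1}\sum_{m=j}^N(J*q_{jm})|\Delta_m|\ \ge\ JW_n-\frac1{c_1}\sum_{m=0}^{n-1}\rho_m|\Delta_m|-C\rho_n .
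\]
Here the terms with $m\ge n$ were estimated by \eqref{eq:debt} and $\rho_m\le2^{20\lambda(m-n)}\rho_n$. With $H=g_n-c_1\lambda W_n$ we conclude that
\begin{equation}\label{eq:Z}
Z\ge\Psi+(B-3-K_0\Psi)-JH-C\rho_n .
\end{equation}

\textsc{Step 4: Testing at scale $\ell_n$.}
Put
\[
h=\ell_n\rho_n(0),\qquad w(t)=\Big(1-\frac1h\int_0^tJ\Big)_+ .
\]
By \eqref{eq:flux} and \eqref{eq:harnack}, $w\ge1/2$ on $[0,\ell_{n+3}]$ and $w=0$ on $[4\ell_n,\infty)$. Moreover $h\ge4^{-N}$, and $\rho_n\le2\rho_n(0)$ on $[0,4\ell_n]$. So \eqref{eq:trunc} and \eqref{eq:max} give $Y_t\le Y_0+Ch$ on this interval. By Lemma~\ref{lem:drift}(ii), with all integrals taken over $[0,4\ell_n]$,
\[
\E\int wZ=\E\int(-w')(Y_t-Y_0)\le Ch .
\]
Since $T_tK_0\Psi\le e^tK_0\Psi$, the choice of $B$ gives
\[
\E\int w\,(B-3-K_0\Psi)\ge(B-3)\frac{\ell_n}{16}-4e^4\ell_n(\beta+C_1)=0 .
\]
Now insert \eqref{eq:Z} and use $wJ=-\frac h2(w^2)'$. After division by $h/2$ we get
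\begin{equation}\label{eq:test}
\frac{A_{\ell_{n+3}}\Psi(x)}{8\rho_n(0)}\le\E\int(-w^2)'\,H(X_t)\dif t+C .
\end{equation}

It remains to replace the average of $H$ by $H(x)$. If a function $g$ has drift bounded by $b$, then Lemma~\ref{lem:drift}(ii) shows that
\[
\Big|\E\int(-w^2)'g(X_t)\dif t-g(x)\Big|\le\min(4\ell_nb,\,2\|g\|_\infty).
\]
For $g=g_n$ this is at most $8$. For $g=T[\gamma_{jm}]a_m=K_{m-1}T[\gamma_{jm}]|\Delta_m|$ it is at most $C2^{-\delta(m-j)}\min(2^{m-n},1)$, and the sum of these numbers over $j<n$, $m\ge j$ is bounded. Hence the right-hand side of \eqref{eq:test} is at most $H(x)+C$. Together with \eqref{eq:VW} and $\rho_n\lesssim2^{20\lambda n}$, this proves \eqref{eq:point}.
\end{proof}

For a Feller semigroup, $A_t$ maps non-negative lower semicontinuous functions to functions of the same kind, since these are increasing limits of functions in $C_0(E)$. This lets us pass to infinitely many scales.

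\begin{thm}\label{thm:main}
Let $(T_t)$ be Feller, and let $u$ be harmonic with $|y\partial_yu|\le1$.
\begin{enumerate}[(i)]
\item If $E$ is compact, there is a point at which \eqref{eq:main} holds with absolute constants $c,C>0$.
\item Let $\mu$ be an invariant probability measure and $U$ an open set with $\mu(U)>0$. The set of $x\in U$ at which \eqref{eq:main} holds for some $c,C>0$ has full dimension.
\end{enumerate}
At each of these points, either $V(x,0)<\infty$ or $\liminf_{y\to0}u(x,y)/V(x,y)>0$.
\end{thm}
\begin{proof}
Let $f=u(\cdot,1/N)$ and $v_k=\frac12\int_{\ell_{k+1}}^{\ell_k}|T[\chi^t]f|\dif t/t$. Then $V_n$ is the variation of $P_yf$ over $\ell_n\le y^2\le1$. By Lemmas~\ref{lem:dom} and \ref{lem:bloch}, Proposition~\ref{prop:point} applies to an absolute multiple of $f$. Given a bounded $\Psi_N\ge0$ with $\beta_N=\inf K_0\Psi_N$, it yields a point $x_N$ with $K_0\Psi_N(x_N)\le\beta_N+C$ and
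\begin{multline}\label{eq:xN}
c\lambda\int_y^1|\partial_su(x_N,s+\tfrac1N)|\dif s+c\,2^{-20\lambda n}A_{\ell_{n+3}}\Psi_N(x_N)\\
\le u(x_N,y+\tfrac1N)-u(x_N,1+\tfrac1N)+C(1+\beta_N)
\end{multline}
whenever $y\le1$, $\ell_n\le y^2<\ell_{n-1}$ and $n\le N-3$. For (i), take $\Psi_N=0$ and $\lambda=\delta/1000$, and pass to a limit point of $(x_N)$.

For (ii), let $\Psi,\varepsilon$ be as in Definition~\ref{def:full}, and take $\lambda\le\varepsilon/21$. As $K_0\Psi$ is integrable, we may multiply $\Psi$ by a positive constant and assume $K_0\Psi(x_0)\le1$ at some $x_0\in U$. Let $U'\subset U$ be a compact neighbourhood of $x_0$. Since $K_0C_0(E)$ is dense in $C_0(E)$ and $K_01=1$, there is a bounded $\Theta\ge0$ with
\[
K_0\Theta>K_0\Theta(x_0)+C+1\qquad\text{outside }U'.
\]
Put $\Psi_N=\Theta+\min(\Psi,N)$. Then $\beta_N\le K_0\Theta(x_0)+1$, which forces $x_N\in U'$. Let $x$ be a limit point of $(x_N)$. By \eqref{eq:xN} it satisfies an inequality of the form \eqref{eq:main}. The right-hand side of \eqref{eq:xN} is $O(n+1)$, uniformly in $N$. Lower semicontinuity and monotone convergence therefore give $A_{\ell_{n+3}}\Psi(x)=O((n+1)2^{20\lambda n})$. Hence $A_t\Psi(x)=O(t^{-\varepsilon})$.
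\end{proof}

\subsection{The case of positive functions}
Here the differences need not be bounded. We allow limits of dominated sequences so as to include boundary data that are measures.

\begin{thm}\label{thm:positive}
Let $(T_t)$ be Feller with invariant probability measure $\mu$. Let $f^{(i)}\ge0$ be bounded with $\int f^{(i)}\dif\mu\le1$, and let $(v_k^{(i)})_k$ be dominated by $f^{(i)}$ with constants independent of $i$. Suppose that for each $k$ the functions $v_k^{(i)}$ converge uniformly to a continuous function $v_k$. Then:
\begin{enumerate}[(i)]
\item $\mu\{V_n\le M\}\ge c\exp(-Cn/M^2)$ for all $n$ and all $M\ge C$.
\item If $U$ is open and $\mu(U)>0$, then $\{x\in U:\sum_kv_k(x)<\infty\}$ has full dimension.
\end{enumerate}
\end{thm}

For a positive harmonic $u$ with $\int u(\cdot,1)\dif\mu=1$, take $f^{(i)}=u(\cdot,1/i)$ and apply Lemma~\ref{lem:dom} with $\psi=\chi$. This gives \eqref{eq:small} and the full dimension of $\{V(\cdot,0)<\infty\}$.

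\begin{proof}
Fix $n$ and $\lambda$. Choose $f=f^{(i)}$ with $V_n\le V_n^{(i)}+1$, and put $q_m=\sum_{k<n}\kappa_{km}*\theta_{m-1}$. Since $\sum_m\|q_m\|_1<\infty$, for some $\tau\ge4$ we have
\begin{equation}\label{eq:cut}
V_n\le2+\sum_{m\in\mathbb Z}T[q_m\one_{[-\tau,\tau]}]|\Delta_m| .
\end{equation}
Start the process with distribution $\mu$. Let $\sigma_m(t)=0$ for $t\le0$ and $\sigma_m(t)=-\sgn\Delta_m(X_t)$ for $t>0$. The process $\sum_{m=0}^N\ell_m\rho_mf_m$ is non-negative, with initial expectation at most $2$. By \eqref{eq:drift}, its drift is at most $f_0-\lambda\sum_{m=0}^N\rho_m|\Delta_m|$. Letting $N\to\infty$ gives
\begin{equation}\label{eq:gain}
\lambda\,\E\int_0^{3\tau}\sum_{m\ge0}\rho_m|\Delta_m|\dif t\le3\tau+2 .
\end{equation}

Let $I=[\tau,2\tau]$. By \eqref{eq:flux}, $\int_IJ_n$ is comparable to $\tau$. Define a probability measure on $E$ by
\[
\int g\dif\nu=\E\int_IJ_n(t)g(X_t)\dif t\Big/\E\int_IJ_n(t)\dif t .
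\]
Lemma~\ref{lem:flux} gives $J_n*q_m\lesssim\rho_m$ for $m\ge0$ and $J_n*q_m\lesssim2^{\delta m}$ for $m<0$. As $J_n$ is adapted, $\E[J_n(t)T_sg(X_t)]=\E[J_n(t)g(X_{t+s})]$. Thus \eqref{eq:cut}, \eqref{eq:gain} and $\int|\Delta_m|\dif\mu\le2$ yield
\begin{equation}\label{eq:nu}
\int V_n\dif\nu\lesssim1+\frac1\tau\,\E\int_0^{3\tau}\Big(\sum_{m\ge0}\rho_m|\Delta_m|+\sum_{m<0}2^{\delta m}|\Delta_m|\Big)\dif t\lesssim\frac1\lambda .
\end{equation}
By Cauchy--Schwarz and Lemma~\ref{lem:L2}, $\nu(F)\lesssim e^{\lambda^2n}\mu(F)^{1/2}$ for every Borel set $F$. If $\lambda$ is a suitable multiple of $1/M$, then \eqref{eq:nu} gives $\nu\{V_n\le M\}\ge1/2$. This proves (i).

For (ii), let $\Psi,\varepsilon$ be as in Definition~\ref{def:full}, and take $\lambda\le\varepsilon/21$. The Markov property and the upper bound in \eqref{eq:flux} give
\begin{equation}\label{eq:nupsi}
\int A_{\ell_k}\Psi\dif\nu\lesssim2^{20\lambda k}\int\Psi\dif\mu,\qquad0\le k\le n .
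\end{equation}
Choose an open set $U'$ with compact closure in $U$ and $\mu(U')>0$. By right-continuity there is $j$ such that, with some probability $p>0$, we have $X_t\in U'$ for almost all $t\le4\ell_j$. The interval $I$ contains at least $\tau/(8\ell_j)$ non-overlapping intervals of length $4\ell_j$. Stationarity and the lower bound in \eqref{eq:flux} now give $\nu(U')\gtrsim p\,2^{-20\lambda j}$ for all $n\ge j$. By \eqref{eq:nu} and \eqref{eq:nupsi}, there are points $x_n\in U'$ for which
\[
V_n(x_n)+\sum_{k=0}^n2^{-21\lambda k}A_{\ell_k}\Psi(x_n)
\]
is bounded in $n$. Any limit point $x$ satisfies $\sum_kv_k(x)<\infty$ and $A_t\Psi(x)=O(t^{-\varepsilon})$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Bounded functions and ergodic averages}

\begin{thm}
There is an absolute constant $C$ such that the following holds on every compact metric space $E$.
\begin{enumerate}[(i)]
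\item If $u$ is bounded and harmonic for a Feller semigroup, then at some point $x$
\[
\int_0^\infty|\partial_yu(x,y)|\dif y\le C\|u\|_\infty .
\]
\item Let $R$ be a positive operator on $C(E)$ with $R1=1$, and put $R_n=\frac1n\sum_{j=0}^{n-1}R^j$. For every $f\in C(E)$ there is a point $x$ with
\[
\sum_{k=0}^\infty|R_{2^{k+1}}f(x)-R_{2^k}f(x)|\le C\|f\|_\infty .
\]
\end{enumerate}
\end{thm}

In particular, on the torus $\mathbb T^d$ the constant in (i) does not depend on $d$.

\begin{proof}
By compactness, it suffices to prove each bound for every finite truncation of the integral or sum. In (i) we have $|y\partial_yu|\le\|\chi\|_1\|u\|_\infty$. Apply Theorem~\ref{thm:main}(i) to $u(x,ry)$ and the semigroup $(T_{r^2t})$, with $r$ large.

In (ii), assume $\|f\|_\infty=1/2$ and fix $n$. Consider the following process on $E\times[0,1)$. The second coordinate moves with speed $2^n$ modulo $1$, and each time it returns to $0$ the first coordinate makes one step with kernel $R$. Regard $f$ as a function of the first coordinate. Then $|\Delta_m|\le1$, and
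\[
|A_{\ell_k}f(x,s)-R_{2^{n-k}}f(x)|\le2^{k-n},\qquad0\le k\le n .
\]
By Lemma~\ref{lem:dom} with $\psi=2\cdot\one_{[0,1/2]}-\one_{[0,1]}$, the sequence $v_k=|A_{\ell_{k+1}}f-A_{\ell_k}f|$ is dominated by $f$. Proposition~\ref{prop:point} with $\Psi=0$ gives a point where $V_n\le C$. The errors $2^{k-n}$ have bounded sum.
\end{proof}

\subsection{Lipschitz domains}
For the next statement, \cite{Fromherz} gives dimension $d-1$ on $C^{1,\mathrm{Dini}}$ domains and the lower bound $d-2+\gamma$ in general.

\begin{thm}
Let $u$ be a positive harmonic function on a bounded Lipschitz domain $\Omega\subset\R^d$. The set of $\xi\in\partial\Omega$ such that
\begin{equation}\label{eq:cone}
\int_\Gamma|\nabla u(z)|\dist(z,\partial\Omega)^{1-d}\dif z<\infty
\end{equation}
for every nontangential cone $\Gamma$ at $\xi$ has Hausdorff dimension $d-1$ in every surface ball.
\end{thm}
\begin{proof}
The statement is local. We may therefore assume that $\partial\Omega$ is the radial graph of a positive Lipschitz function over the unit sphere, and that $u(0)=1$. Let $\mathscr Pg$ be the harmonic extension of a function $g$ on $E=\partial\Omega$. As in \cite{Fromherz} we use dilations, and put
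\[
T_tg(\xi)=\mathscr Pg(e^{-t}\xi),\qquad Q_tg(\xi)=e^{-t}(\nabla\mathscr Pg)(e^{-t}\xi).
\]
Since $\mathscr PT_sg(z)=\mathscr Pg(e^{-s}z)$, the family $(T_t)$ is a Feller semigroup and $Q_{t+s}=Q_tT_s$. Harmonic measure $\mu$ at the origin is invariant.

The distance from $e^{-t}\xi$ to $\partial\Omega$ is comparable to $\min(t,1)$. The gradient estimate for positive harmonic functions therefore gives $|\dot T_tg|+|Q_tg|\lesssim t^{-1}T_t|g|$, with constants depending on $\Omega$. Harnack's inequality gives $T_t|g|\lesssim A_{2t}|g|$. So Lemma~\ref{lem:grad} and Theorem~\ref{thm:positive} apply to $f^{(i)}(\xi)=u(e^{-1/i}\xi)$. With $G_t(\xi)=|\nabla u(e^{-t}\xi)|$, we obtain
\begin{equation}\label{eq:major}
\int_0^1T_tG_t(\xi)\dif t<\infty
\end{equation}
on a set of full dimension in every surface ball.

Let $z\in\Gamma\cap e^{-2t}\partial\Omega$ with $t\le1$. Subharmonicity of $|\nabla u|$ and Harnack's inequality give
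\[
|\nabla u(z)|\le\mathscr PG_t(e^tz)\le C_\Gamma\,T_tG_t(\xi).
\]
This slice of $\Gamma$ has area $O(t^{d-1})$, so \eqref{eq:major} implies \eqref{eq:cone}.

It remains to apply Lemma~\ref{lem:dim}, with $\pi$ the surface measure, $D=d-1$ and $b=1$. By Dahlberg's theorem \cite{Dahlberg}, $\mathrm d\mu/\mathrm d\pi\in L^2(\pi)$, which gives the second hypothesis. The third follows from the standard fact \cite{JK} that $B(\xi,2r)\cap\partial\Omega$ has harmonic measure at least $c(\Omega)>0$ at every point of $B(\xi,r)\cap\Omega$.
\end{proof}

\subsection{Absolute summability of Fourier series}
Consider the Riesz means
\[
S_R^af(x)=\sum_{|n|<R}(1-|n|/R)^a\hat f(n)e^{inx}.
\]
A Fourier series is \emph{absolutely summable of order $a$} at $x$ if $R\mapsto S_R^af(x)$ has bounded variation on $[1,\infty)$. The first part of the next theorem is a convolution statement of the kind studied in \cite{Bourgain2}. The second part shows that admissibility of the kernel gives the exact range of $a$.

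\begin{thm}
If $a>1$, the Fourier series of every finite positive measure, and hence of every bounded real function, is absolutely summable of order $a$ on a set of Hausdorff dimension one. There is a continuous real function whose Fourier series is nowhere absolutely summable of order $1$.
\end{thm}
\begin{proof}
For the rotation group, $R\partial_RS_R^a=T[\psi^{1/R}]$, where $\psi$ has Fourier transform $a|\xi|(1-|\xi|)_+^{a-1}$. Thus $\int\psi=0$ and $|\psi|+|\psi'|\lesssim(1+|s|)^{-\min(a,2)}$, so $\psi$ is admissible for $a>1$. Apply Lemma~\ref{lem:dom}, Theorem~\ref{thm:positive} and Lemma~\ref{lem:dim}, with $f^{(i)}$ the Fej\'er means of the normalized measure.

Now let $S_R=S_R^1$. Call a real trigonometric polynomial $p$ \emph{$M$-rough} if $\hat p(0)=0$ and, for some $L$, we have $\sum_{r=1}^{L-1}|S_{r+1}p-S_rp|\ge M$ everywhere. For trigonometric polynomials $g_0,g$ and fixed $r\ge1$,
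\[
S_{rn}\big(g_0+g\,p(n\,\cdot)\big)(x)=g_0(x)+g(x)(S_rp)(nx)+O(1/n).
\]
So the means of $g_0+g\,p(n\,\cdot)$ have variation at least $M|g(x)|-O(1/n)$ over $n\le R\le Ln$. Adding terms with frequencies outside $[-Ln,Ln]$ does not change this. We use this observation twice.

The Fej\'er kernels $F_r$ satisfy $\sum_r|F_{r+1}(x)-F_r(x)|=\infty$ for every $x$. Indeed $F_r(0)=r$, and for $x\ne0$ the terms equal $c_x|\sin((r+\frac12)x)|/r+O(r^{-2})$ with $c_x>0$. By compactness, some partial sum exceeds $M+1$ everywhere. Hence $p=1-F_N$ is $M$-rough for large $N$, and $p\le1$.

Let $1/\varepsilon\ge\|p\|_\infty$ be an even integer. With rapidly increasing $n_j$, define $q_0=0$ and
\[
q_{j+1}=q_j+\varepsilon\big(q_j-(-1)^j\big)\,p(n_j\,\cdot),\qquad0\le j<1/\varepsilon .
\]
Where $p(n_j\,\cdot)\le0$, the value $q_{j+1}$ is a convex combination of $q_j$ and $(-1)^j$. Elsewhere $|q_{j+1}|\le|q_j|+\varepsilon(|q_j|+1)$. So $q=q_{1/\varepsilon}$ satisfies $|q|\le(1+2\varepsilon)^{1/\varepsilon}\le e^2$. The functions $z_j=|q_j-(-1)^j|$ satisfy $z_{j+1}\ge2-2z_j$. Hence $z_j+z_{j+1}\ge1$ and $\varepsilon\sum_{j<1/\varepsilon}z_j\ge1/2$. By the observation, $q$ is $M/3$-rough.

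Finally, let $q^{(i)}$ be this polynomial for $M=4^i$, and put $f(x)=\sum_{i\ge1}2^{-i}q^{(i)}(m_ix)$. Then $f$ is continuous. If the integers $m_i$ increase fast enough, the observation shows that $R\mapsto S_Rf(x)$ has variation at least $2^i/3-1$ for every $i$ and every $x$.
\end{proof}

\end{document}
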